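# Equilateral chains can lock, and stick unknots can be stuck

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polygonal chain in $\mathbb R^3$ with all edges of length one can be locked. We also prove that there are equilateral unknotted polygons that cannot be deformed to a planar polygon, even if the edge lengths are allowed to change. For every knot type, the space of $n$-gons of that type has $n^{\Theta(n)}$ components. The proofs rest on a rigidity theorem: a dense family of segments that may not pass through one another can move only projectively.

## 1. Introduction

Farber and Fromm [FF] study the space $E_d(\ell)$ of polygons in $\mathbb R^d$ with edge lengths $\ell$. They ask how much of the geometry of a mechanism is determined by the topology of its configuration space. For $d\ge3$ and generic $\ell$, they show that $E_d(\ell)$ is connected or empty, and that its topology records exactly the chamber of $\ell$, up to permutation.

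In their model, bars may pass through one another. The configuration space of a physical mechanism is the subset of *embedded* configurations, and in $\mathbb R^3$ even its components are poorly understood. They are the subject of Farber's Problem 1 in the list [AIM]. We show that a single component can determine the whole shape of the mechanism, to any prescribed accuracy.

### Definitions

A *chain* is an open polygonal path in $\mathbb R^3$, and a *polygon* is a closed one. Vertices are labelled. A chain or polygon is *embedded* if its edges have positive length and meet only in the common vertices of consecutive edges. We write:

- $\mathrm{Arm}(\ell)$ for the space of embedded chains with edge lengths $\ell=(l_1,\dots,l_n)$, and $\mathrm{Arm}_n=\mathrm{Arm}(1,\dots,1)$;
- $\mathrm{Geo}_n$ for the space of embedded $n$-gons with arbitrary edge lengths;
- $\mathrm{Equ}_n\subset\mathrm{Geo}_n$ for the subspace where all lengths equal $1$;
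- $\mathrm{Geo}_n(K)$ and $\mathrm{Equ}_n(K)$ for the polygons of a given tame, unoriented knot type $K$.

These spaces are semialgebraic, so their components are path components. We write $b_0$ for the number of components. A chain is *locked* if its component in $\mathrm{Arm}(\ell)$ contains no straight chain.

The distance $|P-Q|$ is the largest distance between corresponding vertices. *Congruent* means related by an orientation-preserving isometry. Put $\hat x=(x,1)\in\mathbb R^4$. Polygons $(p_i)$ and $(q_i)$ are *projectively equivalent* if $A\hat p_i=\lambda_i\hat q_i$ for some matrix $A$ with $\det A>0$ and some numbers $\lambda_i>0$.

### Previous results

Chains cannot lock in the plane (Connelly, Demaine and Rote [CDR]) or in dimension at least four (Cocan and O'Rourke [CO]). In $\mathbb R^3$, Cantarella and Johnston [CJ] and Biedl et al. [B+] found locked chains, and unknots that cannot be made convex with their lengths fixed. These examples depend on having both long and short edges. To my knowledge, the following questions have remained open since the 1990s.

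1. *Can an equilateral chain lock?* See [B+], [DO, Chapter 6], and Streinu's Problem 2 in [AIM].
2. *Is the space of equilateral unknots with $n$ edges connected?* It is for $n\le6$, by work of Randell, Millett–Orellana and Calvo; see [Ca].
3. *Is the space of all unknots with $n$ edges connected?* In Calvo's words [Ca], the question is "whether there exist topological unknots which are geometrically knotted". He proved that there are none for $n\le7$.

The best bounds I know on the total number of components are those of Kolpakov and Rivin [KR]:
$$n^{(2/3+o(1))n}\le b_0(\mathrm{Geo}_n)\le n^{(3+o(1))n}.$$
Their lower bound counts distinct knot types.

### New results

We answer all three questions.

**Theorem A.** *For all $\Lambda\ge1$ and $\varepsilon>0$ there is $n_0$ with the following property. For every $n\ge n_0$ and every $\ell\in[1,\Lambda]^n$ there is a locked chain $P\in\mathrm{Arm}(\ell)$ such that every chain in its component is congruent to a chain within $\varepsilon$ of $P$. In particular, equilateral chains can lock.*

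**Theorem B.** *Let $K$ be any knot type, for example the unknot, and let $\varepsilon>0$. For all large $n$ there is $P\in\mathrm{Equ}_n(K)$ such that:*

1. *every polygon in the component of $P$ in $\mathrm{Equ}_n$ is congruent to one within $\varepsilon$ of $P$;*
2. *every polygon in the component of $P$ in $\mathrm{Geo}_n$ is non-planar, and is projectively equivalent to one within $\varepsilon$ of $P$.*

**Theorem C.** *As $n\to\infty$,*
$$b_0(\mathrm{Arm}_n)=n^{(2+o(1))n},\qquad b_0(\mathrm{Equ}_n)=n^{(2+o(1))n},\qquad b_0(\mathrm{Geo}_n)=n^{(3+o(1))n}.$$
*For every fixed knot type $K$,*
$$b_0(\mathrm{Equ}_n(K))\ge n^{(1-o(1))n},\qquad b_0(\mathrm{Geo}_n(K))\ge n^{(3/2-o(1))n}.$$

A random equilateral chain has independent uniform edge directions. A random equilateral polygon is such a chain conditioned to close.

**Corollary D.** *There is $c>0$ such that, for large $n$, every component of $\mathrm{Arm}_n$ or $\mathrm{Equ}_n$ has probability at most $e^{-cn}$. In particular, all but an exponentially small fraction of equilateral chains are locked.*

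The proofs use compactness and give no numerical value for $n_0$.

### The idea

Take a long chain whose edges approximate every unit segment in a ball. If it moves a little, edges that nearly cross must stay on the same side of each other. In the limit of infinite density, this forces intersecting lines to go to intersecting lines, so the motion is projective (§3). If lengths are preserved, the motion is rigid. Hence a small motion is always much smaller than it was assumed to be, and the chain can never get away (§4). To prescribe the knot type, we double the chain to a thin ribbon and close it with a cap that is topologically free but geometrically held (§6).

Step 1 in §3 uses Fort's theorem [Fo] on generic continuity, and Step 3 is the classical Möbius net argument. Doubling a locked chain to obtain an unknot is an idea from [B+].

## 2. Preliminaries

Let $B_r$ be the open ball of radius $r$ about the origin. A *segment* $e=(a,b)$ is an ordered pair of distinct points, also regarded as the set $[a,b]$. Its line is $L(e)$. For $e=(a,b)$ and $f=(c,d)$ define the *bracket*
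$$[e,f]=\det(\hat a,\hat b,\hat c,\hat d).$$
It is symmetric, and vanishes exactly when $e$ and $f$ are coplanar. Projective equivalence preserves embeddedness, planarity, and the signs of the brackets of edges.

The pair $(e,f)$ is *facing* if the lines are not parallel and their mutually nearest points are interior to $e$ and $f$. This is an open condition. The pair is *crossing* if in addition $[e,f]=0$, so that the segments meet at an interior point. It is *$\delta$-facing* if every pair $(\tilde e,\tilde f)$ with $|\tilde e-e|\le\delta$ and $|\tilde f-f|\le\delta$ is facing.

We use the following elementary facts. An angle is *nondegenerate* if it is neither $0$ nor $\pi$.

**(F1)** Being $\delta$-facing is an open condition. If $\mathcal K$ is a compact set of crossing pairs and $\delta$ is small, then every pair within $\delta$ of $\mathcal K$ is $\delta$-facing.

**(F2)** Facing edges of an embedded chain or polygon have nonzero bracket.

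**(F3)** The function $t\mapsto[e,f+t\nu]$ is affine. Its slope is nonzero exactly when $\nu$ and the directions of $e$ and $f$ are linearly independent.

**(F4)** A line coplanar with each of two distinct lines through a point $y$ passes through $y$ or lies in their plane. So a line coplanar with each of three non-coplanar lines through $y$ passes through $y$.

**(F5)** Suppose two consecutive edges of a chain form a nondegenerate angle. Then small changes in the endpoints of the chain, its edge lengths, and the directions of its other edges can be absorbed by moving these two edges slightly. Indeed, the strict triangle inequalities persist.

**(F6)** A chain can be made embedded by an arbitrarily small perturbation that preserves its lengths. So can an equilateral polygon with a nondegenerate angle.

To prove (F6) for a chain, choose the edge directions one at a time. The forbidden directions lie on finitely many great circles. For a polygon, remove the two edges at a nondegenerate angle and make the remaining chain embedded. The removed vertex can range over a circle, and each removed edge then sweeps out part of a circular cone. A line meets such a cone in at most two points unless it is a generator. So only finitely many positions of the vertex are forbidden.

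## 3. Rigidity of dense families of segments

A *$\delta$-displacement* is a compact set $\Gamma$ of pairs of segments $(e,e')$, with $|e-e'|\le\delta$, such that
$$[e,f]\,[e',f']\ge0\quad\text{whenever }(e,e'),(f,f')\in\Gamma\text{ and }(e,f)\text{ is }\delta\text{-facing}.\tag{1}$$
The elements of $\Gamma(e)=\{e':(e,e')\in\Gamma\}$ are the *images* of $e$. A segment may have many images, and they need not have the same length as $e$. A projective transformation $T$ *governs* $e$ if $L(e')=T(L(e))$ for every image $e'$ of $e$.

**Theorem 1.** *Let $W=B_R$ with $R\ge10$. Let $S$ be a compact set of segments, each of which meets $W$, and let $\mathcal N$ be a neighbourhood of the identity in $\mathrm{PGL}_4(\mathbb R)$. The following holds for all sufficiently small $\delta$. If $\Gamma$ is a $\delta$-displacement in which every unit segment contained in $W$ has an image, then some $T\in\mathcal N$ governs every $e\in S$.*

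*Proof.* Every smallness requirement on $\delta$ below depends only on $R$, $S$ and $\mathcal N$. In particular, the crossing pairs used in Steps 2 and 4 lie in fixed compact sets of crossing pairs, so they are $\delta$-facing by (F1).

Put $U_1=B_{R-1/2}$ and $U=B_{R-3/4}$. For $x\in U_1$ and a unit vector $u$, let $\sigma(x,u)=(x-u/2,\,x+u/2)$. This segment lies in $W$. Let $u_1,\dots,u_4$ be unit vectors along the four diagonals of a cube. Any three are independent, and their lines make angles greater than $70^\circ$.

**Step 1: many segments keep their incidences.** Call a unit segment $\sigma\subset W$ *tame* if, for every $\delta$-facing crossing pair $(\sigma,e)$,
$$[\sigma',e']=0\quad\text{for all }\sigma'\in\Gamma(\sigma),\ e'\in\Gamma(e).$$
Each of the following conditions implies that $\sigma$ is tame.

- (i) For every $\sigma'\in\Gamma(\sigma)$, the distance from $\sigma'$ to $\Gamma(\sigma+w)$ tends to $0$ as $w\to0$.
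- (ii) All images of $\sigma$ lie on one line.

To see this, fix $e,e',\sigma'$. By (F3), choose $\nu$ so that $[\sigma+t\nu,e]$ has the sign of $t$. For small $t$, the segment $\sigma+t\nu$ has an image, and the pair $(\sigma+t\nu,e)$ is $\delta$-facing. By (1), every image $\sigma'_t$ of $\sigma+t\nu$ satisfies $t\,[\sigma'_t,e']\ge0$.

Under (i), we can choose $\sigma_t'\to\sigma'$. Letting $t\to0$ from both sides gives $[\sigma',e']=0$.

Under (ii), compactness of $\Gamma$ gives $\sigma'_\pm\in\Gamma(\sigma)$ with $[\sigma'_-,e']\le0\le[\sigma'_+,e']$. The segments $\sigma'_\pm$ and $\sigma'$ lie on one line and point the same way. So both brackets are positive multiples of $[\sigma',e']$, which therefore vanishes.

We claim that there is a residual set $G\subset U_1$ such that $\sigma(x,u_j)$ is tame for all $x\in G$ and all $j$. For a closed ball $Z\subset\mathbb R^6$ with rational centre and radius, the set
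$$\{x\in U_1:\Gamma(\sigma(x,u_j))\cap Z\ne\emptyset\}$$
is closed in $U_1$, so its boundary is nowhere dense. Let $G$ be the complement of these countably many boundaries. If a point of $G$ belongs to one of these sets, it belongs to its interior. Taking small balls $Z$ containing $\sigma'$ gives (i).

**Step 2: concurrent segments stay concurrent.** Say that a unit segment *runs through* $x$ if it contains $x$ at distance at least $1/20$ from both ends. Call $x\in U_1$ *good* if there is a point $F(x)$ that lies on $L(e')$ for every unit segment $e$ running through $x$ and every $e'\in\Gamma(e)$. The segments $\sigma(x,u_1)$ and $\sigma(x,u_2)$ show that $F(x)$ is then unique, and that
$$|F(x)-x|\le C\delta\tag{2}$$
for an absolute constant $C$.

Suppose $x$ is the midpoint of four tame segments $\sigma_j$ whose directions are within $1^\circ$ of the $u_j$. We show that $x$ is good. Choose images $\sigma'_j$. They are pairwise coplanar by tameness, and any three have independent directions. By (F4), their lines share a point $y$. A unit segment $e$ running through $x$ crosses at least three of the $\sigma_j$ at an angle of at least $30^\circ$. Each image $e'$ is therefore coplanar with three of the $\sigma_j'$, and (F4) gives $y\in L(e')$.

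In particular, all points of $G$ are good. Now let $x\in U$ be arbitrary. The set of $w\in B_{1/4}$ for which both $x+w$ and $x-w$ lie in $G$ is residual, hence dense. Choose such a $w$ close to $u_j/5$. The segment $\sigma(x,w/|w|)$ runs through the good points $x\pm w$, and $F(x+w)\ne F(x-w)$ by (2). So it is tame by (ii). Doing this for $j=1,\dots,4$ shows that every point of $U$ is good.

**Step 3: $F$ is projective on $U$.** The map $F$ is continuous. Indeed, if $x_k\to x$, then along a subsequence the images of $\sigma(x_k,u_1)$ and $\sigma(x_k,u_2)$ converge to images of $\sigma(x,u_1)$ and $\sigma(x,u_2)$. The intersection points of their lines converge as well.

Moreover, $F$ maps each chord of $U$ into a line. For an interval of length at most $4/5$ this holds because one unit segment in $W$ runs through all its points. If two such intervals overlap in length at least $2/5$, they are mapped into the same line, by (2).

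Fix a tetrahedron $abcd\subset U$ with centroid $o$. By (2), for small $\delta$ there is $T\in\mathcal N$, close to the identity, that agrees with $F$ at these five points. Put $F_0=T^{-1}F$, and let $\Phi\subset U$ be its fixed set. Then $\Phi$ is closed in $U$ and obeys the following rule:

> If $x\in U$ is the intersection of two distinct lines, each containing two points of $\Phi$, then $x\in\Phi$.

Let $m$ and $m'$ be the midpoints of $ab$ and $cd$. The points $F_0(m)$, $o$, $F_0(m')$ are collinear, with $F_0(m)$ on the line $ab$ and $F_0(m')$ on the line $cd$. Only one line through $o$ meets both of these skew lines, so $m,m'\in\Phi$. In the same way all six edge midpoints lie in $\Phi$.

Suppose that $\Phi$ contains the vertices and side midpoints of a triangle. Intersecting the medians with the midlines shows that it contains the midpoints of the three midlines. The lines through pairs of these three points meet the sides at their quarter points, so $\Phi$ contains those too. The four half-size triangles therefore inherit the hypothesis. By induction and closedness, $\Phi$ contains the whole triangle.

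So $\Phi$ contains the boundary of the tetrahedron. Every point of $U$ lies on two distinct lines through the interior of the tetrahedron. Hence $\Phi=U$, that is, $F=T$ on $U$. Consequently $T$ governs every unit segment that runs through two points of $U$.

**Step 4: $T$ governs $S$.** By compactness there is $\rho\in(0,1/20)$ such that every $e\in S$ contains two distinct points that lie in $B_{R-2\rho}$ and are at distance at least $\rho$ from the ends of $e$. Let $x$ be one of them, and let $e'\in\Gamma(e)$.

Let $v$ be a unit vector within $10^\circ$ of the direction from $x$ to the origin (any direction if $x=0$). For $0.8\le s\le1$ we have
$$|x+sv|^2\le|x|^2-2s|x|\cos10^\circ+s^2<(R-3/4)^2.$$
By convexity it suffices to check the second inequality at $|x|=0$ and $|x|=R$, where it follows from $R\ge10$.

So the unit segment $\sigma_v=(x-\rho v,\ x+(1-\rho)v)$ lies in $W$ and runs through the points $x+0.8v$ and $x+0.9v$ of $U$. It is governed by $T$, and hence tame by (ii).

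For a nonempty open set of such $v$, the segment $\sigma_v$ crosses $e$ at an angle greater than $5^\circ$. For these $v$, the line $L(e')$ is coplanar with $T(L(\sigma_v))$. By (F4), $T(x)\in L(e')$. This holds for two points $x$ of $e$, so $L(e')=T(L(e))$. ∎

## 4. Packed chains cannot move

From now on fix $\Lambda\ge1$, and put $R=10\Lambda^3$ and $W=B_R$.

### The cap and its guards

This configuration is needed only to prescribe the knot type. For Theorem A it can be ignored.

Let $H$ be the horizontal plane tangent to $W$ at its north pole. The *cap* is an equilateral triangle $D\subset H$ of side $1$, centred at the pole. The *stem* is a vertical unit segment going up from a point of $W$ to a vertex $w$ of $D$.

For each side $c$ of $D$, choose two distinct planes containing $c$, both within $10^\circ$ of vertical. In each of these six planes $\Pi$ choose three *guards*. A guard is a narrow inverted V made of two unit edges. Its apex is slightly above $H$, both its edges cross $c$, and both its feet lie in $W$. The small triangle that a guard cuts off above $H$ is its *tip*. We choose the eighteen guards so that their tips are pairwise disjoint.

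Number the guards in $\Pi$ by $j=1,2,3$ in their order along $c$. Let $g_j$ be the first edge of guard $j$, and let $\nu$ be a unit normal to $\Pi$. For $t>0$, the *$t$-shifted* guard $j$ is its translate by $(-1)^jt\nu$. Thus $c$ weaves between the three shifted guards.

Fix a compact set $S$ of segments, each meeting $W$, that contains a neighbourhood of each of the following, in both orientations: the stem, the edges of the guards, and all segments in $\overline W$ with length in $[1/\Lambda,\Lambda]$. This is possible because these segments form a compact set and meeting $W$ is an open condition.

### Packed configurations

An embedded chain or polygon $P$ is *$(\alpha,\eta)$-packed* if it satisfies three conditions.

- **(P1)** All angles between consecutive edges lie in $(\alpha,\pi-\alpha)$.
- **(P2)** Every unit segment in $\overline W$ is at distance less than $\eta$ from some edge of $P$.
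- **(P3)** Every edge $e$ either belongs to $S$ or is *guarded*. This means that $e$ is within $\eta$ of an oriented side $c$ of $D$, and that for each of the six guards of $c$ there is an edge $f$ of $P$ within $\eta$ of $g_j$ such that $[e,f]$ has the sign of $[c,\,g_j+(-1)^j\nu]$.

Given $\delta$, say that $Q$ *agrees* with $P$ if, for every $\delta$-facing pair of edges of $P$, the corresponding edges of $Q$ have a bracket of the same sign. These signs are nonzero by (F2).

**Lemma 2.** *Fix $\alpha>0$. For every sufficiently small $\delta>0$ there is $\eta>0$ with the following property. Let $P$ be $(\alpha,\eta)$-packed, let $|Q-P|\le\delta$, and suppose that $Q$ agrees with $P$.*

*(a) If $P$ is a polygon, then $Q$ is projectively equivalent to a polygon within $\delta/2$ of $P$.*

*(b) If $Q$ has the same edge lengths as $P$, then $Q$ is congruent to a chain or polygon within $\delta/2$ of $P$.*

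*Proof.* Fix a small $\delta$, and suppose that $(P^k,Q^k)$ are counterexamples to one of the two statements, with $\eta_k\to0$. Let $\Gamma_k$ be the finite set of pairs consisting of an edge of $P^k$ and the corresponding edge of $Q^k$. After passing to a subsequence, $\Gamma_k$ converges in the Hausdorff metric to a compact set $\Gamma$.

Since being $\delta$-facing is open, $\Gamma$ is a $\delta$-displacement. By (P2), every unit segment in $W$ has an image. Theorem 1 gives a projective transformation $T$ that governs $S$. By our choice of $\delta$, it is as close to the identity as we need.

*The guarded edges.* Let $(c,c')\in\Gamma$ with $c\notin S$. By (P3), $c$ is a side of $D$, and for each of its guards there is $g_j'\in\Gamma(g_j)$ with
$$[c',g_j']\,[c,g_j+(-1)^j\nu]\ge0.$$
Put $c''=T^{-1}c'$, a segment close to $c$. Since $g_j\in S$, the segment $T^{-1}g_j'$ lies on $L(g_j)$ and points the same way as $g_j$. Write $\kappa_j=[c,g_j+\nu]\neq0$. As $T^{-1}$ preserves the signs of these brackets, we get
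$$(-1)^j\kappa_j\,[c'',g_j]\ge0.\tag{3}$$

Fix one of the two planes $\Pi$ through $c$, and let $h$ be the signed distance from $\Pi$ in the direction $\nu$. Let $y_j$ be the point of $L(c'')$ whose orthogonal projection to $\Pi$ lies on $L(g_j)$. The affine function $t\mapsto[c'',g_j+t\nu]$ vanishes at $t=h(y_j)$, and its slope has the sign of $\kappa_j$. So (3) says that
$$h(y_1)\ge0,\qquad h(y_2)\le0,\qquad h(y_3)\ge0.$$
Since $c''$ is close to $c$, the point $y_2$ lies strictly between $y_1$ and $y_3$. As $h$ is affine, it vanishes on $L(c'')$. This holds for both planes, so $L(c'')=L(c)$. Thus $T$ governs every segment that has an image.

*The vertices.* Choose any vertex $p^k$ of $P^k$ that is not an end of a chain, and let $q^k$ be the corresponding vertex of $Q^k$. Along a subsequence, $p^k\to p$ and $q^k\to q$, and the two incident edges give limits $(e,e'),(f,f')\in\Gamma$. By (P1), $L(e)\cap L(f)=\{p\}$. Hence $q\in L(e')\cap L(f')=\{Tp\}$. It follows that
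$$\max_i|q_i^k-Tp_i^k|\to0,\tag{4}$$
where the ends of a chain are omitted from the maximum. In case (a) this gives $|T^{-1}Q^k-P^k|\to0$, a contradiction.

*Fixed lengths.* Consider case (b). By (P2), each unit segment $(x,y)$ in $W$ is a limit of edges of the $P^k$ other than the two end edges. So (4) gives $|Tx-Ty|=1$.

Write $T(x)=N(x)/d(x)$, where $N$ and $d$ are affine and have no common zero. The identity
$$|N(x)d(y)-N(y)d(x)|^2=d(x)^2d(y)^2$$
holds on an open subset of the connected analytic manifold $\{|x-y|=1\}$, hence on all of it. If $d$ were nonconstant, we could choose $d(x)=0\ne d(y)$ and deduce $N(x)=0$, which is impossible. So $T$ is affine and preserves unit distances. Being close to the identity, it is an orientation-preserving isometry.

Finally, let $(e,e')\in\Gamma$ be a limit of end edges. The segments $e'$ and $Te$ have the same line, direction and length, and they agree at one endpoint. So they coincide, and (4) holds for all vertices. Again $|T^{-1}Q^k-P^k|\to0$, a contradiction. ∎

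**Theorem 3.** *Fix $\alpha>0$. For every sufficiently small $\delta>0$ there is $\eta>0$ such that the following holds for every $(\alpha,\eta)$-packed $P$.*

*(a) If $P$ is an $n$-gon, every $Q$ in its component in $\mathrm{Geo}_n$ is projectively equivalent to a polygon within $\delta/2$ of $P$.*

*(b) Every $Q$ reachable from $P$ through embedded configurations with the same edge lengths is congruent to a configuration within $\delta/2$ of $P$.*

*In both cases $Q$ agrees with $P$ and is not planar.*

*Proof.* Take $\eta\le\delta$ as in Lemma 2. By (P2), any configuration within $\delta$ of $P$ has a vertex within $2\delta$ of each point of $\overline W$. Its convex hull therefore contains $B_2$. So non-planarity will follow from the other assertions.

Let $X$ be the component in question. Let $\sim$ denote projective equivalence in case (a) and congruence in case (b). Let $Y$ be the set of $Q\in X$ that agree with $P$ and are equivalent to a configuration at distance at most $\delta/2$ from $P$. Then $P\in Y$. We show that $Y$ is open and closed in $X$.

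If $Q$ is close to a point of $Y$, then it agrees with $P$ and is equivalent to a configuration within $\delta$ of $P$. Lemma 2 gives $Q\in Y$. So $Y$ is open.

Now let $Q^k\in Y$ converge to $Q\in X$. Choose $P^k\sim Q^k$ with $|P^k-P|\le\delta/2$, and pass to a subsequence with $P^k\to P^*$. It suffices to show that $Q\sim P^*$. For then $P^*$ is embedded, the relevant brackets of $P^*$ are nonzero by (F2), and they have the required signs by continuity.

In case (b) this is clear. In case (a), write $A_k\hat p_i^k=\lambda_i^k\hat q_i^k$ with $\|A_k\|=1$. Passing to a limit gives $A\ne0$ with
$$\det A\ge0,\qquad A\hat p_i^*=\lambda_i\hat q_i,\qquad\lambda_i\ge0.$$
If $A$ is invertible, we are done. Suppose instead that its kernel contains a point $z\in\mathbb{RP}^3$.

Let $\lambda(x)$ be the last coordinate of $A\hat x$. This affine function is nonnegative at the vertices of $P^*$. It does not vanish at all of them, since then $A=0$. So $\lambda>0$ on $B_2$, and $z\notin B_2$.

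By (P2), $P^*$ has edges $e_1,e_2,e_3$ within $2\delta$ of the unit segments centred at the origin along the coordinate axes. No two of them are adjacent. We claim that some line through $z$ meets two of them.

The point $z$ lies outside one of the three coordinate planes. Project from $z$ onto that plane. The two axis segments in the plane cross, and their projections still cross after small perturbations of the segments and of $z$. Since $\mathbb{RP}^3\setminus B_2$ is compact, the allowed perturbation is uniform in $z$. This proves the claim for small $\delta$.

The map $x\mapsto A\hat x/\lambda(x)$ sends each $e_j$ onto the corresponding edge of $Q$, and it identifies points of $B_2$ that are collinear with $z$. So two non-adjacent edges of $Q$ meet. This contradicts the embeddedness of $Q$. ∎

## 5. Locked chains

**Lemma 4.** *There are $n_1$ and $\alpha>0$, depending only on $\Lambda$, with the following property. Let $e,f$ be segments with lengths in $[1/\Lambda,\Lambda]$, such that $e$ ends in $\overline W$ and $f$ starts in $\overline W$. Let $N\ge n_1$ and $l_1,\dots,l_N\in[1/\Lambda,\Lambda]$. Then the end of $e$ can be joined to the start of $f$ by a chain with these lengths, not necessarily embedded, whose interior vertices lie in $W$. All its angles, including those with $e$ and $f$, lie in $(\alpha,\pi-\alpha)$.*

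*Proof.* From $x\in\overline W$, take a step of the prescribed length aimed almost exactly at the origin (in any direction if $x=0$), and not collinear with the previous edge. If $|x|\ge2\Lambda$, this reduces $|x|$ by at least $1/(2\Lambda)$. Otherwise the step ends in $B_{2\Lambda}$. Take $M=\lceil2\Lambda R\rceil$ such steps forward from $e$, and $M$ backward from $f$. We reach points $x,y\in B_{2\Lambda}$, which we may take to be distinct.

Put $k=\lceil5\Lambda^2\rceil$ and $n_1=2M+k$, and first let $N=n_1$. The $k$ unused lengths sum to at least $5\Lambda$. Together with $|x-y|<4\Lambda$, they form a list in which each number is less than the sum of the others. So they are the sides of a convex polygon inscribed in a circle. This gives a chain from $x$ to $y$ with nondegenerate angles. It lies in $W$, because $2\Lambda+k\Lambda<R$. Rotating it about the line $xy$ makes the angles at $x$ and $y$ nondegenerate too.

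By (F5), nearby data $(e,f,l_1,\dots,l_N)$ have nearby solutions. The set of data is compact, so one $\alpha$ works for all of them.

For $N>n_1$, take the first edge of a solution for $l_1,\dots,l_{n_1}$ as the new $e$, and use induction. ∎

**Proof of Theorem A.** Take $\alpha$ from Lemma 4. Take a small $\delta\le\varepsilon/\Lambda$, and then $\eta$ from Theorem 3. Choose unit segments $f_1,\dots,f_r\subset W$ such that every unit segment in $\overline W$ is within $\eta/2$ of one of them. We call these segments the *net*. Choose $0<\mu<\eta/2$ so that each $f_j$ stays in $W$ when lengthened by at most $\mu$.

Let $n$ be large and $\ell\in[1,\Lambda]^n$. Consider the indices that are multiples of $n_1+1$ and are at most $n-n_1$. By the pigeonhole principle, $r$ of them have lengths in a common interval $[l,l+\mu]$ with $l\in[1,\Lambda]$. The size of $n$ needed for this does not depend on $\ell$.

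Divide all lengths by $l$, so that they lie in $[1/\Lambda,\Lambda]$. Place the $r$ chosen edges along the net. Use Lemma 4 to fill in the pieces between them, and also the initial and final pieces, using arbitrary auxiliary segments at the two ends. Then make the chain embedded by (F6).

If the perturbation is small, the chain is $(\alpha,\eta)$-packed, with all edges in $S$. Theorem 3(b) applies. In particular, no chain in its component is planar, so none is straight. Scaling back by $l$ proves the theorem. ∎

## 6. Stuck knots

**Proof of Theorem B.** By Theorem 3, it suffices to find $\alpha>0$ such that, for every $\eta>0$ and all large $n$, there is an $(\alpha,\eta)$-packed polygon in $\mathrm{Equ}_n(K)$.

**Step 1: a base polygon.** Represent $K$ by a polygon in the cubic lattice with unit edges. To change the parity of the number of edges, replace a highest horizontal edge by the other two sides of an equilateral triangle standing above it. Remove any straight angles by a small perturbation, using (F5). We obtain equilateral polygons of type $K$, of both parities, with all angles nondegenerate.

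Let $A$ be either of them. Choose a vertex $v$ of $A$, and a unit segment $e_0$ starting at $v$ whose direction is independent of the two edges of $A$ at $v$. Take $\Lambda\ge2$ so large that $A\cup e_0\subset W$ for both choices of $A$.

**Step 2: a dense path to the cap.** Given $\eta$, choose a net as in §5 and a small $t\in(0,\eta/2)$. By Lemma 4 there is an equilateral chain $\gamma$ from $v$ to $w$ that starts with $e_0$, traverses the net and the eighteen $t$-shifted guards, and ends with the stem. Apart from the guards and the stem, it lies in $W$. Its number of edges $N$ can be any sufficiently large integer.

Decrease the constant $\alpha$ of Lemma 4 so that $(\alpha,\pi-\alpha)$ also contains the angles of $A$, of $D$ and of the guards, and the angles between the edges meeting at $v$ or $w$. This $\alpha$ does not depend on $\eta$, $t$ or $N$.

The part of $A\cup\gamma$ on or above $H$ consists of $w$ and the upper sides of the eighteen shifted tips. The base of each shifted tip lies either in the interior of $D$ or outside $D$. In the first case, replace a thin neighbourhood of the base in $D$ by a thin polyhedral tent covering the tip. The tips are disjoint, so the tents can be chosen disjoint. This gives an embedded disc $D'$, lying on or above $H$, with
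$$\partial D'=\partial D,\qquad D'\cap(A\cup\gamma)=\{w\}.\tag{5}$$

As in (F6), perturb the edge directions of $\gamma$ so that $A\cup\gamma$ is an embedded graph and no edge of $\gamma$ is horizontal. Translate $w$, $D$, $D'$ and $H$ along with the end of $\gamma$, keeping the same names. For a small perturbation, (5) still holds: the last edge reaches $H$ from below, and the rest of $A\cup\gamma$ has positive distance from $D'$.

**Step 3: doubling the path.** Choose a horizontal vector $\tau$ that is not parallel to the plane of any two consecutive edges of $\gamma$. For small $s>0$, the ribbon
$$\Sigma_s=\gamma+[0,s]\tau$$
is an embedded disc. Indeed, consecutive parallelograms meet only in their common side, and the others are disjoint.

Let $a,b$ be the directions of the edges of $A$ leaving $v$, and let $u$ be the direction of the first edge of $\gamma$. These vectors are independent, and $\tau$ is not parallel to $u$. After interchanging $a$ and $b$ if necessary, there is a linear form $\varphi$ with
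$$\varphi(u)=0,\qquad\varphi(a)<0<\varphi(b),\qquad\varphi(\tau)>0.$$

Cut $A$ open at $v$. Using (F5), move the end of the edge with direction $b$ from $v$ to $v+s\tau$, keeping all lengths fixed. Close the gap with the short segment $[v,v+s\tau]$, and call the result $A_s$.

The form $\varphi$ is strictly monotone along the short segment and its two neighbouring edges. Elsewhere $A_s$ is a small perturbation of $A$. So $A_s$ is embedded and has type $K$. The first parallelogram of $\Sigma_s$ lies in the slab $\varphi(v)\le\varphi\le\varphi(v+s\tau)$, which the two neighbouring edges meet only at their endpoints. Hence, for small $s$,
$$A_s\cap\Sigma_s=[v,v+s\tau].$$

Open $\partial D$ at $w$ in the same way, staying in the plane $H$. We obtain a simple planar quadrilateral with three unit sides and the short side $[w,w+s\tau]$. Let $D_s$ be the region it bounds, modified by the same tents as before. For small $s$, this disc misses $A_s$ and all parallelograms of $\Sigma_s$ except the last. The last one meets it only in the short side, because it otherwise lies below $H$.

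So $\Sigma_s\cup D_s$ is an embedded polyhedral disc that meets $A_s$ exactly in the boundary arc $[v,v+s\tau]$. Push this arc across the disc. The result is an embedded polygon $P$ of type $K$. It consists of $\gamma$, the three unit sides of the quadrilateral, the chain $\gamma+s\tau$ traversed backwards, and the opened copy of $A$.

**Step 4: $P$ is packed.** All edges of $P$ have length $1$. Make the perturbations in Steps 2 and 3 small enough, in particular small compared with $t$. Then (P1) and (P2) hold, and all edges other than the three cap edges lie in $S$. For the original cap we have
$$[c,\,g_j+(-1)^jt\nu]=t\,[c,\,g_j+(-1)^j\nu]\ne0.$$
These signs survive the perturbations, so the three cap edges are guarded.

If $A$ has $n_A$ edges, then $P$ has $n_A+2N+3$ edges. Using both parities of $n_A$, we obtain all large $n$. ∎

## 7. The number and size of the components

### Upper bounds in Theorem C

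For $\mathrm{Geo}_n$ the bound is due to [KR]. The same method covers all three spaces. We use the following theorem of Basu, Pollack and Roy [BPR]. Let $V\subset\mathbb R^k$ be a real variety of dimension at most $k'$, defined by polynomials of degree at most $d$. The realizations on $V$ of all sign conditions of $s$ polynomials of degree at most $d$ have in total at most
$$\sum_{j\le k'}\binom sj4^j\,d(2d-1)^{k-1}$$
components.

Embeddedness imposes a fixed semialgebraic condition on each pair of edges. It is therefore decided by the signs of $O(n^2)$ polynomials of bounded degree. Take $k\le3n+3$, with $k'=2n+3$ in the equilateral cases and $k'=3n$ for $\mathrm{Geo}_n$. The bound becomes $(O(n))^{k'}$, as required.

### Lower bounds in Theorem C

We add a few edges that measure the positions of all the others. For $m\ge10$, a *marker* is a unit segment in $B_5$, parallel to a coordinate axis, whose midpoint satisfies the following condition: its coordinate along the segment and one other coordinate lie in $\frac1{10}\mathbb Z$, and its remaining coordinate lies in $\frac1m\mathbb Z$. There are $O(m)$ markers.

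**Lemma 5.** *There is a compact set $\mathcal K$ of crossing pairs, independent of $m$, with the following property. Let $e\subset\overline{B_4}$ have length in $[1,2]$. There are eight markers $g$, with each pair $(e,g)$ within $2/m$ of $\mathcal K$, such that if $[e,g][\tilde e,g]\ge0$ for all eight, then $L(\tilde e)$ passes within $3/m$ of two points of $e$ that are at least $1/10$ apart.*

*Proof.* Some coordinate, say $x_1$, varies by more than $1/2$ along $e$. So $e$ meets two planes $x_1\in\frac1{10}\mathbb Z$ at distance at least $1/10$ from its ends. Let $y$ be one of the two intersection points.

In the plane through $y$, choose two markers parallel to the $x_3$-axis, one strictly on each side of $y$. Take their $x_2$-coordinates within $2/m$ of $y_2$, and the $x_3$-coordinate of their midpoints within $1/10$ of $y_3$. Choose two more markers with the roles of $x_2$ and $x_3$ exchanged. Translating any of these by at most $2/m$ makes it cross $e$ at $y$, at an angle of at least $30^\circ$ and at distance at least $1/10$ from all endpoints. This defines $\mathcal K$.

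The brackets of $e$ with two such parallel markers have opposite signs. By (F3) and the hypothesis, $\tilde e$ is coplanar with a parallel line lying between them or through one of them. So $\tilde e$ is coplanar with two lines in the plane that meet within $3/m$ of $y$. By (F4), $L(\tilde e)$ passes through their intersection or lies in the plane. It cannot lie in one of the two parallel planes, since it must also meet the other. ∎

Take $\Lambda\ge2$ and $\alpha<\pi/6$ as in the previous constructions. Choose $\delta$ small enough for Theorem 3 and for (F1) applied to $\mathcal K$. Then choose $\eta$ and a net. Put $m=\lfloor n/\log n\rfloor$.

By Lemma 4 there is a fixed equilateral chain with $O(m)$ edges that traverses the net and all markers, and ends at the origin. Continue it by $N$ *free* edges. Each free edge points within $60^\circ$ of the direction to the origin (an arbitrary direction at the origin itself), and makes an angle in $(\pi/6,5\pi/6)$ with the previous edge. The allowed directions have area bounded below.

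We consider two cases. In case $\kappa=2$, the free edges have length $1$. In case $\kappa=3$, they have any length $l\in[1,2]$. The free vertices stay in $\overline{B_2}$, because $|x|^2-l|x|+l^2\le4$ when $|x|\le2$ and $l\le2$.

A vertex is the intersection of the lines of its two edges, and these make an angle bounded away from $0$ and $\pi$. Lemma 5 therefore gives a constant $C$ with the following property, for large $m$. If corresponding free vertices of two of our chains are more than $C/m$ apart, then some incident edge and some marker have brackets of strictly opposite signs in the two chains. Moreover, in the first chain this pair is within $2/m$ of $\mathcal K$.

At each free step we can choose among at least $cm^\kappa$ positions that are pairwise more than $C/m$ apart, where $c>0$ is a constant. This gives at least
$$(cm^\kappa)^N=n^{(\kappa-o(1))N}$$
chains, any two of which are distinguished by a sign as above. Complete them in one of three ways, using the same edge labels throughout the family.

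- For $\mathrm{Arm}_n$, add one more free edge and apply (F6). Here $N=n-O(m)$.
- For $\mathrm{Equ}_n$ or $\mathrm{Geo}_n$, close the chain by Lemma 4. Make it embedded by (F6), or by a generic perturbation if $\kappa=3$. Again $N=n-O(m)$.
- For $\mathrm{Equ}_n(K)$ or $\mathrm{Geo}_n(K)$, insert the chain into the path $\gamma$ of §6. That construction does not require the inserted edges to have length $1$. Here $N=n/2-O(m)$.

Take all perturbations so small that the distinguishing signs survive and the corresponding pairs are $\delta$-facing. The resulting configurations are packed, and none agrees with another. By Theorem 3 they lie in different components. This proves all the lower bounds in Theorem C. ∎

### Proof of Corollary D

The idea that one locked pattern makes long random chains locked appears in [DLO].

By Theorem A, some $\mathrm{Arm}_k$ is disconnected. It has finitely many components, each open, so each has probability at most some $\theta<1$. Restriction to $k$ consecutive edges maps a component of $\mathrm{Arm}_n$ into one component of $\mathrm{Arm}_k$. Disjoint blocks of edges are independent. So each component of $\mathrm{Arm}_n$ has probability at most $\theta^{\lfloor n/k\rfloor}$.

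For polygons, let $\psi_j$ be the density of a sum of $j$ independent uniform unit vectors. The first $n-4$ edge directions $u_i$ of a random polygon have density $\psi_4(-\sum u_i)/\psi_n(0)$ with respect to the product measure. The function $\psi_4$ is bounded, since its Fourier transform $(\sin|\xi|/|\xi|)^4$ is integrable. By the local central limit theorem, $\psi_n(0)$ is of order $n^{-3/2}$. So each component of $\mathrm{Equ}_n$ has probability $O\big(n^{3/2}\theta^{\lfloor(n-4)/k\rfloor}\big)$. ∎

## 8. Remaining questions

We have not determined, or explicitly bounded, the least number of edges in a locked equilateral chain or a stuck unknot. For a fixed knot type, Theorem C determines the logarithm of the number of components only up to a factor of two. It is natural to ask whether the unknot alone accounts for $n^{(2+o(1))n}$ components of $\mathrm{Equ}_n$.
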